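\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\epsilon}

\title{The $k$th choice number of graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Suppose that every vertex $v$ of a graph $G=(V,E)$ is given a list $S(v)$ of
colors. A {\em $k$-fold coloring} from these lists selects $k$ colors of $S(v)$
for each $v$, in such a way that no color is selected at both ends of an edge.
Following Erd\H{o}s, Rubin and Taylor~\cite{ERT}, we call $G$
{\em $(\ell:k)$-choosable} if such a coloring exists whenever all the lists have
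size $\ell$. The least such $\ell$ is the {\em $k$th choice number} $ch_k(G)$.
The {\em fractional chromatic number} $\chi_f(G)$ is the least real $r$ for which
some random stable set contains each vertex with probability at least $1/r$.
Equal lists show that $ch_k(G)\ge k\chi_f(G)$.

Gutner~\cite[Theorem 1.1]{G} (see also~\cite{GT}) proved that
$ch_k(G)\le k(\chi(G)+\eps)$ for all $k$ beyond a threshold that depends on $G$
and $\eps$. Alon, Tuza and Voigt~\cite{ATV} showed that the correct constant is
$\chi_f(G)$, and that $ch_k(G)=k\chi_f(G)$ for suitable $k$. The thresholds
obtained in these papers depend on the number of vertices. For instance, giving
each color to a random stable set shows that $ch_k(G)\le(1+\eps)k\chi_f(G)$ once
$k$ exceeds a constant multiple of $\eps^{-2}\log|V|$. The Local Lemma does not
replace $|V|$ by the maximum degree here, since one color may occur in the lists
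of arbitrarily many vertices.

We determine the best threshold in terms of the maximum degree, up to a constant
factor. Let $k_0(\Delta,\eps)$ be the least integer such that
$ch_k(G)\le(1+\eps)k\chi_f(G)$ for all $k\ge k_0(\Delta,\eps)$ and all graphs $G$
of maximum degree at most $\Delta$. Throughout, $\Delta\ge3$ and logarithms are
natural. The positive constants $c_1,c_2,\ldots$ and those implied by $O$ and
$\Theta$ are absolute.

\begin{theo}
\label{main}
There is an $\eps_0>0$ such that for all $\Delta\ge3$ and $0<\eps\le\eps_0$,
$$
k_0(\Delta,\eps)=\Theta\left(\min\left\{\frac{\log^2\Delta}{\eps^4},\
\frac{\Delta}{\eps^2}\right\}\right).
$$
\end{theo}

The upper bound comes from two estimates with different proofs. The first is
the stronger one when $k$ is not too large compared with $\Delta$.

\begin{theo}
\label{polylog}
If $G$ has maximum degree at most $\Delta$, then for every $k\ge1$,
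$$
ch_k(G)\le\chi_f(G)\left(k+c_1k^{3/4}\sqrt{\log\Delta}+c_1\log^2\Delta\right).
$$
\end{theo}

\begin{theo}
\label{sqrt}
If $G$ has maximum degree at most $\Delta$, then for every $k\ge1$,
$$
ch_k(G)\le\left\lceil\chi_f(G)\left(k+5\sqrt{\Delta k}+12\Delta\right)\right\rceil.
$$
\end{theo}

Concentration inequalities suggest an error of order $\sqrt{k\log\Delta}$. The
next theorem shows that this is false even for bipartite graphs, and that both
error terms above really occur.

\begin{theo}
\label{lower}
For every $\Delta\ge3$ and $k\ge c_2\log^2\Delta$ there is a bipartite graph $G$
of maximum degree at most $\Delta$ such that
$$
ch_k(G)\ge 2k+c_3\min\left\{k^{3/4}\sqrt{\log\Delta},\ \sqrt{\Delta k}\right\}.
$$
\end{theo}

\begin{coro}
\label{bip}
For $k\ge c_2\log^2\Delta$, the maximum of $ch_k(G)-2k$ over the bipartite graphs
of maximum degree at most $\Delta$ is
$\Theta(\min\{k^{3/4}\sqrt{\log\Delta},\sqrt{\Delta k}\})$.
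\end{coro}

We prove no lower bound for smaller $k$, and we do not claim that the error
terms are optimal when $\chi_f(G)$ is prescribed and large.

The closest earlier work involving the degree concerns $k=1$. Alon and
Krivelevich~\cite{AK} conjectured that bipartite graphs satisfy
$ch_1(G)=O(\log\Delta)$. Bradshaw, Mohar and Stacho~\cite{BMS} proved the bound
$0.797\Delta/\log\Delta$ for large $\Delta$. Yu and Yu~\cite{YY} disproved the
conjecture with graphs whose choice number is at least a constant times
$\log^2\Delta/(\log\log\Delta)^3$. Thus the last term in Theorem~\ref{polylog}
cannot be replaced by a smaller power of $\log\Delta$.

Our upper bounds are proved by minimizing a potential and examining its second
derivative at the minimum. The use of a dimension count to find a good direction
goes back to Beck and Fiala~\cite{BF}, and regularized maxima are used in
discrepancy theory by Pesenti and Vladu~\cite{PV}. Repeated halving is a familiar
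device, see for example~\cite{A}. In the lower bound, Brouwer's theorem selects
a product measure adapted to a given coloring, an idea which appears
in~\cite{YY}. We combine it with an inequality of Talagrand~\cite{T} and with a
construction that resembles the zig-zag product~\cite{RVW}.

\section{An upper bound for very large $k$}

This section contains the proof of Theorem~\ref{sqrt}. We let each color be a
convex combination of stable sets, and show that the minimum of a suitable
eigenvalue is attained only when each color is a single stable set.

\begin{lemma}
\label{l21}
Let $G$ have maximum degree at most $\Delta$, let all lists have size $\ell$, and
let $0<\eps\le1/2$. Then one can select at least
$$
\frac{\ell}{(1+2\eps)\chi_f(G)}-\frac{3\Delta}{\eps}
$$
colors from every list so that adjacent vertices receive disjoint sets.
\end{lemma}

\noindent{\bf Proof}\,
We may assume that $G$ is connected. For a color $c$, put
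$V_c=\{v:c\in S(v)\}$, and let $x^c$ range over the convex hull of the indicator
vectors of the stable subsets of $V_c$. Put $g(z)=z+\eps z^2$ and $\alpha=\eps/3$.
Let $A$ be the adjacency matrix of $G$, and define
$$
M=A-\alpha\operatorname{diag}\Bigl(\sum_{c\in S(v)}g(x^c_v)\Bigr)_{v\in V}.
$$
Choose the vectors $x^c$ so as to minimize the largest eigenvalue $\lambda$ of
$M$. By the Perron--Frobenius theorem $\lambda$ is simple and has a positive unit
eigenvector $\psi$. Write $\pi_v=\psi_v^2$.

Fix a color $c$ and put $w_v=\pi_vg'(x^c_v)$, so that
$\pi_v\le w_v\le(1+2\eps)\pi_v$. The derivative of $\lambda$ with respect to
$x^c_v$ is $-\alpha w_v$. Hence $x^c$ is a convex combination of stable subsets
of $V_c$ of maximum $w$-weight. We claim that it is a single set.

Suppose that two distinct sets $I$ and $J$ occur with positive coefficients. For
$Z\subseteq I\setminus J$ the set $(J\setminus N(Z))\cup Z$ is stable, and so
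$w(Z)\le w(N(Z)\cap(J\setminus I))$. Also $w(I\setminus J)=w(J\setminus I)$. By
the weighted form of Hall's theorem there are numbers $m_{uv}\ge0$, on the edges
with $u\in I\setminus J$ and $v\in J\setminus I$, whose sum at each vertex of
$I\triangle J$ is the $w$-weight of that vertex. In particular
$m_{uv}\le\sqrt{w_uw_v}\le(1+2\eps)\psi_u\psi_v$.

Move $x^c$ in the direction $1_I-1_J$, which is possible with either sign. Then
$\psi^TM'\psi=0$, and the second derivative of a simple largest eigenvalue is
given by
$$
\lambda''=\psi^TM''\psi+2\max_h\left(2h^TM'\psi-h^T(\lambda-M)h\right).
$$
For $h_v=\psi_vf_v$ we have
$$
h^T(\lambda-M)h=\sum_{uv\in E}\psi_u\psi_v(f_u-f_v)^2,\qquad
h^TM'\psi=-\alpha\sum m_{uv}(f_u-f_v).
$$
Maximizing separately on each edge, we get
$$
\lambda''\le-2\alpha\eps\,\pi(I\triangle J)+2\alpha^2\sum\frac{m_{uv}^2}{\psi_u\psi_v}
\le\left(-2\alpha\eps+\alpha^2(1+2\eps)^2\right)\pi(I\triangle J)<0.
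$$
This contradicts minimality and proves the claim.

Thus each color $c$ is given to a stable set $I_c\subseteq V_c$ of maximum
weight. By the definition of $\chi_f$ we have $w(I_c)\ge w(V_c)/\chi_f(G)$, and
therefore $(1+2\eps)\pi(I_c)\ge\pi(V_c)/\chi_f(G)$. Let $n_v$ be the number of
colors given to $v$. Summing over $c$ yields
$\sum_u\pi_un_u\ge\ell/((1+2\eps)\chi_f(G))$. Finally, for every $v$,
$$
-\alpha(1+\eps)n_v=M_{vv}\le\lambda=\psi^TM\psi\le\Delta-\alpha(1+\eps)\sum_u\pi_un_u,
$$
and the lemma follows. $\Box$

\medskip\noindent{\bf Proof of Theorem~\ref{sqrt}}\,
Take $\eps=\min\{1/2,\sqrt{\Delta/k}\}$ in Lemma~\ref{l21}. Then
$(1+2\eps)(k+3\Delta/\eps)\le k+5\sqrt{\Delta k}+12\Delta$. $\Box$

\section{An upper bound for polylogarithmic $k$}

Here we prove Theorem~\ref{polylog} by repeated use of a halving lemma. Let $X$
be a finite set of variables. The {\em literals} are the symbols $x$ and $-x$
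for $x\in X$. A vector $y\in\R^X$ is extended to the literals by $y(-x)=-y(x)$.

\begin{lemma}
\label{halve}
Let $G$ have maximum degree at most $\Delta$, and let every vertex $v$ have a set
$A(v)$ of $n\ge1$ literals. Then there are subsets $B(v)\subseteq A(v)$ with
$$
|B(v)|\ge n/2-c_4n^{3/4}\sqrt{\log(\Delta n)},
$$
such that whenever $u$ and $v$ are equal or adjacent, no literal of $B(u)$ is the
negative of a literal of $B(v)$.
\end{lemma}

To prove this we find vectors $y_v\in\R^X$ such that almost half of the literals
in $A(v)$ are safely positive in $y_v$, and almost all of them have nearly the
same value at $v$ as at all its neighbors. Until the end of the proof we use the
notation
$$
T=\log(\Delta n),\quad \eps=(1000\,T^2/n)^{1/4},\quad \Lambda=T/\eps,\quad
\kappa=\eps^2/T,\quad j=\eps n.
$$
It is enough to obtain $|B(v)|\ge(1/2-O(\eps))n$, so we may assume that $\eps$ is
smaller than any required absolute constant. Then $T\ge2$, $j\ge1$ and
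$1/\eps\le\Lambda\le n$. Moreover
\begin{equation}
\label{param}
\Lambda^2\kappa=T,\qquad \frac{\Lambda}{\kappa n}=\frac{\Lambda^2}{j}=\frac{\eps}{1000},
\qquad \frac{\Lambda^2}{\kappa n}=\frac{T}{1000},\qquad \frac{\Lambda}{\eps^2n}\le1.
\end{equation}
Define $K$ by $(K/2)e^{K^2/4}=2\Lambda$, so that $6\le K\le2\sqrt T$. Let
$\LL=\tr\nabla^2-y\cdot\nabla$ be the Ornstein--Uhlenbeck operator. The first
step is to construct a potential for a single vertex.

\begin{lemma}
\label{vertex}
Let $A$ be a set of $n$ literals and let $\eps\le\tau\le1/2$. There is a smooth
function $\Psi:\R^X\to[0,\infty)$ with the following properties, in which the
implied constants do not depend on $\tau$.
\begin{enumerate}
\item $\Psi(0)=O(\Lambda)$, and truncating the coordinates of $y$ to $[-K,K]$
does not increase $\Psi(y)$.
\item On $[-K,K]^X$ the eigenvalues of $\nabla^2\Psi$ are at least $-O(1)$, and
$$
\LL\Psi+\frac{16}{\kappa}|\nabla\Psi|^2\le-\frac{\Psi}{2}+O(T).
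$$
\item At least $(1/2-\tau-O(\eps+\Psi(y)/\Lambda))n$ literals $a\in A$ satisfy
$y(a)>\tau$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof}\,
Take a smooth nondecreasing function $\sigma$ which equals $0$ on
$(-\infty,\tau]$ and $1$ on $[2\tau,\infty)$, with $\sigma'=O(1/\eps)$ and
$|\sigma''|=O(1/\eps^2)$. For a standard normal variable $Z$ put
$$
g_t(z)=\E\sigma(Z)-\E\sigma\bigl(e^{-t}z+\sqrt{1-e^{-2t}}\,Z\bigr),\qquad
h_t=g_t-\eps g_t^2.
$$
Then $|g_t|\le1$ and $\partial_tg_t=\LL g_t$, so that
\begin{equation}
\label{heat}
\LL h_t=\partial_th_t-2\eps(g_t')^2,\qquad |h_t'|\le2|g_t'|,\qquad
|h_t''|=O(e^{-t}/\eps^2).
\end{equation}
Since $\sigma'$ is a probability density on $[0,1]$, the number $e^t|g_t'(z)|$ is
at most the maximum on $[0,1]$ of the normal density with mean $e^{-t}z$ and
variance $1-e^{-2t}$. Hence
\begin{equation}
\label{slope}
|g_t'(z)|\le e^{-t}\qquad\mbox{if } t\ge1 \mbox{ or } |z|\ge6.
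\end{equation}
As $\E g_t(Z)=0$, it follows that $|g_t(z)|\le e^{-t}(|z|+1)$ for $t\ge1$. Define
$$
H_t(y)=\frac{\Lambda e^{t/2}}{n}\sum_{a\in A}h_t(y(a)),\quad
U=\log\Bigl(1+\int_0^\infty e^{H_t-t}\,dt\Bigr),\quad
W(y)=\frac1n\sum_{a\in A}e^{y(a)^2/4},
$$
and let $\Psi=U+W$. Note that $H_t\to0$ locally uniformly as $t\to\infty$. For a
given $y$, write $\langle\cdot\rangle$ for the average with respect to the
probability measure which has density $e^{H_t-t-U}$ on $[0,\infty)$, and has mass
$e^{-U}$ at one extra point where $H$ is identically zero. Then
$\nabla U=\langle\nabla H\rangle$, and $\nabla^2U$ is $\langle\nabla^2H\rangle$
plus the covariance matrix of $\nabla H$.

We have $H_t(0)\le2\Lambda$, and so $\Psi(0)=O(\Lambda)$. Suppose that
$|y(x)|\ge K$ and that $r$ of the two literals $\pm x$ belong to $A$. By
(\ref{slope}), $|\partial_xU|\le2r\Lambda/n$. On the other hand $\partial_xW$ has
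the sign of $y(x)$ and absolute value at least $2r\Lambda/n$. This proves
property 1.

The bound on the eigenvalues follows from (\ref{heat}), (\ref{param}) and the
convexity of $W$. On $[-K,K]^X$ we have $|\nabla W|^2\le8\Lambda^2/n\le\kappa T$,
and a direct computation gives $\LL W\le-W+2$. A variable occurs in at most two
literals, so (\ref{param}) gives
$$
\frac{33}{\kappa}|\nabla H_t|^2\le\frac{264}{\kappa}
\Bigl(\frac{\Lambda e^{t/2}}{n}\Bigr)^2\sum_{a\in A}g_t'(y(a))^2
\le\eps e^{t/2}\cdot\frac{\Lambda e^{t/2}}{n}\sum_{a\in A}g_t'(y(a))^2.
$$
For $t\le1$ this is absorbed by the negative term in (\ref{heat}). For $t\ge1$
it is at most $T$, by (\ref{slope}). Therefore
$$
\LL U+\frac{32}{\kappa}|\nabla U|^2\le
\Bigl\langle\LL H+\frac{33}{\kappa}|\nabla H|^2\Bigr\rangle\le
\langle\partial_tH\rangle-\frac12\langle H\rangle+T.
$$
Integration by parts gives $\langle\partial_tH\rangle\le1$. Since
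$\langle e^{-H}\rangle=2e^{-U}$, Jensen's inequality gives
$\langle H\rangle\ge U-\log2$. Property 2 follows, using
$|\nabla\Psi|^2\le2|\nabla U|^2+2|\nabla W|^2$.

Finally, $\int_0^{\eps^3}e^{H_t-t}dt\le e^{\Psi}$, so $H_t\le\Psi+4T$ for some
$t\le\eps^3$. For this $t$ the average of $g_t(y(a))$ over $A$ is at most
$\Psi/\Lambda+5\eps$. Also $|g_t-g_0|\le t\sup|\LL\sigma|=O(\eps)$ and
$\E\sigma(Z)\ge1/2-\tau$. So the average of $\sigma(y(a))$ is at least
$1/2-\tau-O(\eps+\Psi/\Lambda)$, which proves property 3. $\Box$

\medskip\noindent{\bf Proof of Lemma~\ref{halve}}\,
We may assume that $G$ is connected. Let $\Psi_v$ be the function given by
Lemma~\ref{vertex} for $A(v)$, where $\tau$ will be specified at the end. Our
unknowns are vectors $y_v\in\R^X$, and real numbers $\phi_{vu}=-\phi_{uv}$ on the
ordered edges. Put $F_v=\Psi_v(y_v)+R_v$, where
$$
R_v=\frac1j\sum_{a\in A(v)}\log\Bigl(1+\sum_{u\in N(v)}\sum_{s=\pm1}
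\exp\bigl(s\Lambda(y_v(a)-y_u(a))+\phi_{vu}-3T\bigr)\Bigr).
$$
Let $\rho$ be the infimum of $\max_vF_v$. The main task is to show that
$\rho=O(T)$.

\medskip\noindent{\bf Step 1:}\, The minimizer.

\noindent
Setting all the unknowns to zero shows that $\rho=O(\Lambda)$. Since
$R_v\ge(\phi_{vu}-3T)/\eps$ and $\phi$ is antisymmetric, we may restrict attention
to $|\phi_{vu}|=O(T)$. Truncating all coordinates to $[-K,K]$ increases neither
$\Psi_v$ nor $R_v$. So the infimum is attained, with $y_v\in[-K,K]^X$ for all $v$.
Among such minimizers take one with the fewest vertices satisfying $F_v=\rho$. If
$F_v=\rho>F_u$ on some edge, a small decrease of $\phi_{vu}$ gives a
contradiction. Hence $F_v=\rho$ for all $v$.

Let $p^s_{vua}$ be the exponential term indexed by $u,s,a$ in $R_v$, divided by
the argument of the logarithm in which it appears. Put
$$
P_{vu}=\frac1j\sum_{a,s}p^s_{vua},\qquad r_v=\sum_uP_{vu},\qquad
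(Pf)(v)=\sum_uP_{vu}(f(u)-f(v)).
$$
Then $P$ generates an irreducible Markov chain on $V$. Let $\pi$ be its stationary
distribution. Norms and orthogonality of functions on $V$ refer to $L^2(\pi)$.

Adding $f(u)-f(v)$ to every $\phi_{vu}$ changes $F_v$ by $(Pf)(v)$ to first order,
and $P$ is invertible on the functions of mean zero. Move the unknowns along any
line through the minimizer, with parameter $t$. By the implicit function theorem,
a smooth correction $f_t$ of mean zero, with $f_0=0$, keeps all the $F_v$ equal
to a common value $\rho_t$. By minimality $\rho'_0=0$ and $\rho_0''\ge0$. We
differentiate the equations $F_v=\rho_t$ and average with respect to $\pi$.

The first derivative shows that
\begin{equation}
\label{first}
\mbox{the derivative of }\sum_v\pi_vF_v\mbox{ vanishes in every direction,}
\end{equation}
where $\pi$ is held fixed. The direction of a single $\phi_{vu}$ gives
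$\pi_vP_{vu}=\pi_uP_{uv}$, so the chain is reversible.

Now let $y$ move in a direction $\xi=(\xi_v)$. Let $\eta(v)$ be the derivative of
$F_v$ in this direction, that is,
$$
\eta(v)=\nabla\Psi_v\cdot\xi_v+\frac{\Lambda}{j}\sum_{u,a,s}s\,p^s_{vua}(\xi_v(a)-\xi_u(a)).
$$
The function $f=f'_0$ satisfies $Pf=-\eta$. The Hessian of
$\log(1+\sum e^{z_i})$ is at most the diagonal matrix of its first derivatives.
Thus $\rho''_0\ge0$ implies
\begin{equation}
\label{second}
0\le\sum_v\pi_v\,\xi_v^T\nabla^2\Psi_v\,\xi_v+
\frac{2\Lambda^2}{j}\sum_{v,u,a,s}\pi_vp^s_{vua}(\xi_v(a)-\xi_u(a))^2+2{\cal E}(f),
\end{equation}
where ${\cal E}(f)=\sum_{v,u}\pi_vP_{vu}(f(u)-f(v))^2$ is the quadratic form of
the self-adjoint operator $-2P$.

\medskip\noindent{\bf Step 2:}\, A dimension count.

\noindent
Take an orthonormal basis of eigenfunctions of $-2P$, and let $f_1,\ldots,f_m$ be
those with eigenvalue at most $\kappa$. The constant function is among them, so
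$m\ge1$. Put $\Phi(v)=(f_1(v),\ldots,f_m(v))$ and $\omega_v=|\Phi(v)|^2$. Then
\begin{equation}
\label{embed}
\sum_v\pi_v\omega_v=m,\qquad\sum_{v,u}\pi_vP_{vu}|\Phi(u)-\Phi(v)|^2\le\kappa m.
\end{equation}
For $b=(b_x)_{x\in X}$ with $b_x\in\R^m$, take the direction
$\xi_v(x)=b_x\cdot\Phi(v)$. Let $Q(b)$ be the right side of (\ref{second}) with
$2{\cal E}(f)$ replaced by $8\|\eta\|^2/\kappa$. This is a quadratic form in $b$.

If $\eta$ is orthogonal to $f_1,\ldots,f_m$, then
${\cal E}(f)\le4\|\eta\|^2/\kappa$, and so $Q(b)\ge0$. These are $m$ linear
conditions on $b$. Hence $Q$ has at most $m$ negative eigenvalues. Each of them is
at least $-O(1)$, by property 2 and the identity $\sum_v\pi_v|\xi_v|^2=|b|^2$.
It follows that $\tr Q\ge-O(m)$.

The trace is the expectation of $Q(b)$ for a standard Gaussian vector $b$. We
have $\sum_{u,s}p^s_{vua}\le1$, and a variable occurs in at most two literals. So
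the Cauchy--Schwarz inequality gives
$$
\E\,\eta(v)^2\le2\omega_v|\nabla\Psi_v|^2+\frac{4\Lambda^2}{j}\sum_uP_{vu}|\Phi(u)-\Phi(v)|^2.
$$
By (\ref{embed}) and (\ref{param}), the middle term of $Q$ has expectation at most
$2\Lambda^2\kappa m=2Tm$, and we conclude that
\begin{equation}
\label{trace}
0\le\sum_v\pi_v\omega_v\Bigl(\tr\nabla^2\Psi_v+\frac{16}{\kappa}|\nabla\Psi_v|^2\Bigr)+O(Tm).
\end{equation}

\medskip\noindent{\bf Step 3:}\, The bound on $\rho$.

\noindent
Put
$$
D_v=\frac{\Lambda}{j}\sum_{u,a,s}s\,p^s_{vua}(y_v(a)-y_u(a)),\qquad
\gamma=\sum_{v,u}\pi_vP_{vu}|\omega_u-\omega_v|.
$$
Apply (\ref{first}) to the direction $\xi_v=\omega_vy_v$, and write
$\xi_v-\xi_u=\omega_v(y_v-y_u)+(\omega_v-\omega_u)y_u$. This gives
$$
\sum_v\pi_v\omega_v(y_v\cdot\nabla\Psi_v+D_v)\le\Lambda K\gamma.
$$
Together with (\ref{trace}) and property 2, this yields
\begin{equation}
\label{drift}
\sum_v\pi_v\omega_v(\Psi_v/2+D_v)\le\Lambda K\gamma+O(Tm).
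\end{equation}

Next we compare $D_v$ with $R_v$. Fix $a\in A(v)$ and let $q=\sum_{u,s}p^s_{vua}$.
The logarithm belonging to $a$ equals the sum of the exponents weighted by the
numbers $p^s_{vua}$, plus the entropy of the distribution formed by these numbers
and $1-q$. This entropy is at most
$$
q\log(2\Delta/q)+q\le q\log(2e\Delta n)+1/n\le2Tq+1/n.
$$
Summing over $a$ and dividing by $j$, we get
$$
D_v\ge R_v+Tr_v-\sum_uP_{vu}\phi_{vu}-1.
$$
By reversibility and antisymmetry,
$$
\sum_{v,u}\pi_v\omega_vP_{vu}\phi_{vu}=
\frac12\sum_{v,u}\pi_vP_{vu}(\omega_v-\omega_u)\phi_{vu}\le O(T\gamma).
$$
Put $\bar r=\sum_v\pi_v\omega_vr_v$. Since $\Psi_v/2+R_v\ge\rho/2$ and
$K\le2\sqrt T$, inequality (\ref{drift}) becomes
$$
\rho m/2+T\bar r\le O(\Lambda\sqrt T\,\gamma)+O(Tm).
$$
We have $|\omega_u-\omega_v|\le|\Phi(u)-\Phi(v)|\,(|\Phi(u)|+|\Phi(v)|)$, so
(\ref{embed}) and the Cauchy--Schwarz inequality give
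$\gamma\le2\sqrt{\kappa m\bar r}$. The first term on the right is therefore
$O(T\sqrt{m\bar r})$, which is at most $T\bar r+O(Tm)$. Hence $\rho=O(T)$, with a
constant that does not depend on $\tau$.

\medskip\noindent{\bf Step 4:}\, Choosing the subsets.

\noindent
Since $\rho$ and all the $|\phi_{vu}|$ are $O(T)$, there is a constant $c_5\ge1$
with the following property. If $|y_v(a)-y_u(a)|\ge c_5\eps$ for some neighbor
$u$ of $v$, then the logarithm belonging to $a$ in $R_v$ exceeds $\rho$. As
$R_v\le\rho$, this happens for at most $j=\eps n$ literals of $A(v)$. Now specify
$\tau=c_5\eps$. By property 3, at least $(1/2-O(\eps))n$ literals of $A(v)$ satisfy
$y_v(a)>\tau$. So the sets
$$
B(v)=\{a\in A(v):\ y_u(a)>0\mbox{ for all }u\in N(v)\cup\{v\}\}
$$
have size at least $(1/2-O(\eps))n$. If $u$ and $v$ are equal or adjacent, all
literals in $B(u)\cup B(v)$ are positive in $y_v$, so no two of them are
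opposite. $\Box$

\medskip\noindent{\bf Proof of Theorem~\ref{polylog}}\,
For $k>\Delta^2$ the result follows from Theorem~\ref{sqrt}, so let
$k\le\Delta^2$. Suppose that the lists have size $\ell$, and that
$N=\ell/\chi_f(G)\ge1$. We approximate an optimal distribution on stable sets by
one with dyadic probabilities. For large $h$ this gives stable sets $I_w$,
$w\in\{0,1\}^h$, and an integer $n_h$ with $2^h(N-1)\le n_h\le2^hN$, such that each
vertex $v$ has a set $A_h(v)$ of exactly $n_h$ pairs $(c,w)$ with $c\in S(v)$ and
$v\in I_w$.

For $r=h,h-1,\ldots,0$ we construct decreasing sets $A_r(v)$, of a common size
$n_r\le2^rN$, that satisfy the following condition.
\begin{quote}
If $u$ and $v$ are equal or adjacent, $(c,w)\in A_r(u)$, $(c,w')\in A_r(v)$, and
$w,w'$ agree in their first $r$ digits, then $w=w'$.
\end{quote}
This is trivial for $r=h$. Given the sets $A_r(v)$, regard $(c,w)$ as a literal
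whose variable is $(c,w_1,\ldots,w_{r-1})$ and whose sign is determined by $w_r$.
By the condition, distinct members of $A_r(v)$ give distinct literals. The subsets
provided by Lemma~\ref{halve} satisfy the condition for $r-1$. After discarding
surplus pairs they have a common size $n_{r-1}\le n_r/2$ with
$$
n_{r-1}\ge n_r/2-O\bigl((2^rN)^{3/4}\sqrt{\log(2^r\Delta N)}\bigr).
$$
Divide by $2^{r-1}$ and sum over $r$. Since $\sum_r2^{-r/4}\sqrt r$ converges,
$$
n_0\ge N-O\bigl(N^{3/4}\sqrt{\log(\Delta N)}\bigr).
$$
The pairs in $A_0(v)$ have distinct colors. If adjacent vertices had a common
color, they would have it with the same $w$, and both would lie in the stable set
$I_w$. So we have found an $n_0$-fold coloring.

Finally put $d=k^{3/4}\sqrt{\log\Delta}+\log^2\Delta$ and
$\ell=\lceil\chi_f(G)(k+c_6d)\rceil$. Since $k\le\Delta^2$ and
$d\ge\log^2\Delta$, the error term is $O(c_6^{3/4}\sqrt{\log c_6}\;d)$. For a large
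constant $c_6$ this is less than $c_6d$, and then $n_0\ge k$. $\Box$

\section{Bipartite graphs with large $k$th choice number}

We now prove Theorem~\ref{lower}, and then deduce Theorem~\ref{main} and
Corollary~\ref{bip}. The first lemma is a form of an inequality of
Talagrand~\cite{T} for general product spaces (see also~\cite{BG}), and we include
its short proof. When $x$ is a point of a product probability space, $x^i$ denotes
the point obtained from $x$ by resampling its $i$th factor.

\begin{lemma}
\label{tal}
If $w$ is a $[0,1]$-valued function on a finite product probability space, then
$$
\Var w\le2\,\E\Bigl(\sum_i\E\bigl[(w(x^i)-w(x))_+^2\mid x\bigr]\Bigr)^{1/2}.
$$
\end{lemma}

\noindent{\bf Proof}\,
Obtain $Y$ from $x$ by resampling each factor independently with probability $t$.
Let $J(t)=\E[w(x)w(Y)]$, so that $\Var w=J(0)-J(1)$. Let $w_i(x)$ be the expectation
of $w(Y)$ given $x$ and given that factor $i$ is not resampled. The pair $(x,x^i)$
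is exchangeable, so
$$
-J'(t)=\sum_i\E\bigl[w(x)(w_i(x)-w_i(x^i))\bigr]
=\sum_i\E\bigl[(w(x^i)-w(x))_+(w_i(x^i)-w_i(x))\bigr].
$$
For fixed $x$ the factors of $Y$ are independent, and hence
$$
t(1-t)\sum_i\E\bigl[(w_i(x^i)-w_i(x))^2\mid x\bigr]\le
\sum_i\Var\E[w(Y)\mid Y_i]\le\Var w(Y)\le\frac14.
$$
Apply the Cauchy--Schwarz inequality for each $x$, and use
$\int_0^1dt/(2\sqrt{t(1-t)})<2$. $\Box$

\medskip
Let $D,s,R$ be positive integers with $D$ even and $R\le\sqrt D$, and put $M=Ds$.
Divide the coordinates of the multiplicative group $\Omega=\{\pm1\}^M$ into $D$
blocks of size $s$. A probability measure on $\Omega$ is {\em admissible} if the
blocks are independent, and each has density between $1/2$ and $3/2$ with respect
to the uniform measure. A {\em step} is a random element of $\Omega$: with
probability $1/2$ it is the identity, and otherwise it is uniform on a uniformly
chosen block and equal to $1$ elsewhere. Let $\mu$ be the distribution of the
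product of $R$ independent steps.

\begin{lemma}
\label{cross}
Let $\pi$ be admissible. Suppose that $\Omega^+$ and $\Omega^-$ are disjoint sets,
each of measure at least $1/5$, whose union has measure at least
$1-R/(2000\sqrt D)$. If $x\sim\pi$ and $m\sim\mu$ are independent, then
$$
Pr(x\in\Omega^-,\ xm\in\Omega^+)\ge\frac{R^2}{4\cdot10^6\cdot6^RD}.
$$
\end{lemma}

\noindent{\bf Proof}\,
Regard the blocks as the factors. Let $w_0$ be the indicator of $\Omega^+$, and put
$$
w_{t+1}(x)=w_t(x)+\Bigl(\frac1D\sum_i\E\bigl[(w_t(x^i)-w_t(x))_+^2\mid x\bigr]\Bigr)^{1/2}.
$$
These functions increase with $t$ and take values in $[0,1]$. As long as
$\E w_t\le\pi(\Omega^+)+1/10\le9/10$ we have $\Var w_t\ge1/500$, because $w_t=1$ on
$\Omega^+$. Lemma~\ref{tal} then gives $\E w_{t+1}\ge\E w_t+1/(1000\sqrt D)$. Hence
$\E w_R\ge\pi(\Omega^+)+R/(1000\sqrt D)$. It follows that
$\E[1_{\Omega^-}w_R]\ge R/(2000\sqrt D)$, and so
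$\E[1_{\Omega^-}w_R^2]\ge R^2/(4\cdot10^6D)$. On the other hand, if $m'$ is a single
step, then
$$
w_{t+1}(x)^2\le2w_t(x)^2+\frac2D\sum_i\E[w_t(x^i)^2\mid x]\le6\,\E_{m'}[w_t(xm')^2].
$$
Therefore $w_R(x)^2\le6^RPr_m(xm\in\Omega^+)$, and the lemma follows. $\Box$

\medskip
Let $L\ge10^9\cdot18^R\sqrt D$ be an even integer. By a theorem of
Friedman~\cite{F}, for every sufficiently large number of vertices there is an
$L$-regular graph $H$ whose adjacency eigenvalues, apart from one equal to $L$, are
at most $3\sqrt L$ in absolute value. Put $\lambda=3/\sqrt L$. For a uniformly
random ordered edge $(q,q')$ of $H$ and real functions $\alpha,\alpha'$ on $V(H)$,
\begin{equation}
\label{mix}
\E[\alpha(q)\alpha'(q')]\le\E\alpha\,\E\alpha'+\lambda\sqrt{\Var\alpha\,\Var\alpha'}.
\end{equation}
We take $|V(H)|$ divisible enough that there are maps $g,m:V(H)\to\Omega$ for which,
when $q$ is uniform, $g(q)$ is uniform and $m(q)$ has distribution $\mu$. Let
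$g_i(q)$ agree with $g(q)$ on block $i$ and equal $1$ elsewhere.

Define a graph $\Gamma$ on $\Omega\times V(H)$ by joining $(x,q)$ to
$$
(x,q')\ \mbox{ and }\ (x\,m(q'),q)\quad\mbox{for } q'\in N_H(q),\qquad
(x\,g_i(q),q)\quad\mbox{for } 1\le i\le D,
$$
and deleting loops. Every element of $\Omega$ is its own inverse, so this relation
is symmetric, and $\Gamma$ has maximum degree at most $D+2L$. A {\em separation} is a
function $f:V(\Gamma)\to\{-1,0,1\}$ such that no edge joins a $1$ to a $-1$. Its
{\em majority} $F(x)$ is the more frequent of the values $\pm1$ among the $f(x,q)$,
with ties broken arbitrarily.

\begin{lemma}
\label{sep}
Let $f$ be a separation with majority $F$. Let $x$ have an admissible distribution
$\pi$, let $q$ be independent and uniform, and put $z=Pr(f(x,q)=0)$. Then:
\begin{enumerate}
\item $Pr(f(x,q)\ne F(x))\le5z$.
\item $|\E[x_cF(x)]-\E x_c\,\E F|\le60z$ for every coordinate $c$.
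\item If $|\E F|\le1/2$, then $z\ge R/(40000\sqrt D)$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof}\,
Call $(x,q)$ {\em deviant} if $f(x,q)\ne F(x)$. Let $\beta(x)$ be the fraction of
$q$ for which this happens, and put $\beta=\E\beta(x)$. An edge of $\Gamma$ whose
ends have different majorities has a deviant end.

Fix $x$, and suppose that the set $\{q:f(x,q)=-F(x)\}$ has density $\delta$, so that
$\delta\le1/2$. By (\ref{mix}), a random ordered edge of $H$ leaves this set with
probability at least $(1-\lambda)\delta(1-\delta)\ge\delta/4$. Every such edge ends
at a zero of $f(x,\cdot)$. So $\delta$ is at most four times the density of these
zeros, and $\beta\le5z$.

Let $c$ lie in block $i$. The point $x^i$ is independent of $x_c$, so the covariance
in part 2 equals $\E[x_c(F(x)-F(x^i))]$. Its absolute value is at most
$$
2Pr(F(x)\ne F(x^i))\le3Pr(F(x)\ne F(xg_i(q))).
$$
The vertex $(x,q)$ is deviant with probability $\beta$. Changing one block changes
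$\pi(x)$ by a factor of at most $3$, so $(xg_i(q),q)$ is deviant with probability at
most $3\beta$. This gives the bound $12\beta\le60z$.

Suppose that part 3 fails, so that $\beta<R/(8000\sqrt D)$. The sets
$\Omega^\pm=\{x:F(x)=\pm1,\ \beta(x)\le1/4\}$ then satisfy the hypothesis of
Lemma~\ref{cross}. Take a random ordered edge $(q,q')$ of $H$, independent of $x$, and
let $p$ be the probability that $x\in\Omega^-$ and $xm(q')\in\Omega^+$. When this
happens, $(x,q)$ or $(xm(q'),q)$ is deviant. Define
$$
\alpha_x(q')=\begin{cases}
\pi(x)&\mbox{if } x\in\Omega^-\mbox{ and } xm(q')\in\Omega^+,\\
\pi(xm(q'))&\mbox{if } x\in\Omega^+\mbox{ and } xm(q')\in\Omega^-,\\
0&\mbox{otherwise.}
\end{cases}
$$
Then $\sum_x\E\alpha_x=2p$ and $\alpha_x\le3^R\pi(x)$. By (\ref{mix}) and the
Cauchy--Schwarz inequality,
$$
p\le\sum_x\E\bigl[\alpha_x(q')1_{(x,q)\ {\rm deviant}}\bigr]
\le\sum_x\Bigl(\frac{\E\alpha_x}{4}+\lambda\sqrt{\beta(x)3^R\pi(x)\E\alpha_x}\Bigr)
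\le\frac p2+\lambda\sqrt{2\cdot3^R\beta p}.
$$
Thus $p\le72\cdot3^R\beta/L$. Lemma~\ref{cross} and the choice of $L$ now give
$\beta>R/\sqrt D$, a contradiction. $\Box$

\medskip
Define a bipartite graph $G$ as follows. For each vertex $w$ of $\Gamma$ take four
vertices $u_w^+,u_w^-,v_w^+,v_w^-$. Join both of $u_w^\pm$ to both of $v_{w'}^\pm$
whenever $w$ and $w'$ are equal or adjacent in $\Gamma$. The maximum degree of $G$
is at most $2(D+2L+1)$.

\begin{lemma}
\label{brouwer}
Suppose that $D$ and $s$ exceed a suitable absolute constant and that $D\le R^2s$.
If $G$ is $(M/2:k)$-choosable, then $M-4k\ge10^{-6}\sqrt{DM}$.
\end{lemma}

\noindent{\bf Proof}\,
We use the $M$ coordinates as colors. For $w=(x,q)$, give $u_w^\pm$ and $v_w^\pm$ the
list $\{c:x_c=\pm1\}$, and adjust its size to $M/2$ by deleting colors or by adding
new private ones. At most $|\sum_cx_c|/2$ colors are added. Consider a $k$-fold
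coloring from these lists. For a coordinate $c$, let $f_c(w)$ be $1$ if $c$ is used
on $u_w^+$ or $u_w^-$, let it be $-1$ if $c$ is used on $v_w^+$ or $v_w^-$, and let
it be $0$ otherwise. Each $f_c$ is a separation. Denote its majority by $F_c$.

The four vertices belonging to $w$ use four disjoint sets of coordinates, each of
size at least $k-|\sum_cx_c|/2$. The number of unused coordinates, plus the four
excesses over this size, equals $\eta(x)=M-4k+2|\sum_cx_c|$. Therefore
\begin{equation}
\label{slack}
|\{c:f_c(w)=0\}|\le\eta(x),\qquad\Bigl|\sum_cf_c(w)\Bigr|\le\eta(x),\qquad
\Bigl|\sum_cx_cf_c(w)\Bigr|\le\eta(x).
\end{equation}

For $\theta\in[-1,1]^M$, let $\sigma\in\{\pm1\}^M$ have independent coordinates with
means $\theta_c$. Let $\pi_\theta$ be the admissible measure in which block $B$ has
density
$$
1+\frac12\,\E_\sigma\operatorname{sign}\Bigl(\sum_{c\in B}\sigma_cx_c\Bigr),
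$$
where $\operatorname{sign}0=0$. By symmetry, under $\pi_\theta$ we have
$\E x_c=b\theta_c$, where $2sb$ is the expected absolute value of a sum of $s$
independent uniform signs. In particular $1/(4\sqrt s)\le b\le1/(2\sqrt s)$. The map
$\theta\mapsto(\E_{\pi_\theta}F_c)_c$ is continuous from $[-1,1]^M$ to itself. By
Brouwer's theorem it has a fixed point $\theta$. From now on we use this
$\pi_\theta$, so that $\E F_c=\theta_c$.

Put $\bar\eta=\E\eta(x)$ and $z_c=Pr(f_c(x,q)=0)$. By (\ref{slack}) and part 1 of
Lemma~\ref{sep},
$$
\sum_cz_c\le\bar\eta,\qquad\Bigl|\sum_c\theta_c\Bigr|\le11\bar\eta,\qquad
\sum_c\E[x_cF_c]\le11\bar\eta.
$$
The sum $\sum_cx_c$ has mean $b\sum_c\theta_c$ and variance at most $3M/2$. Hence
$\bar\eta\le M-4k+22b\bar\eta+2\sqrt{3M/2}$, and since $s$ is large,
\begin{equation}
\label{eta}
\bar\eta\le2(M-4k)+5\sqrt M.
\end{equation}
Part 2 of Lemma~\ref{sep} gives $\E[x_cF_c]\ge b\theta_c^2-60z_c$, and so
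$b\sum_c\theta_c^2\le71\bar\eta$. If at least half of the coordinates have
$|\theta_c|>1/2$, it follows that $\bar\eta\ge M/(2272\sqrt s)$. Otherwise part 3 gives
$$
\bar\eta\ge\frac{MR}{80000\sqrt D}\ge\frac{M}{80000\sqrt s}.
$$
In both cases $\bar\eta\ge\sqrt{DM}/80000$. Since $D$ is large, the lemma follows
from (\ref{eta}). $\Box$

\medskip\noindent{\bf Proof of Theorem~\ref{lower}}\,
Let $\Delta_0$ be a large absolute constant. We take $c_2$ large in terms of
$\Delta_0$.

\medskip\noindent{\bf Case 1:}\, $\Delta\ge\Delta_0$.

\noindent
Put
$$
R=\lfloor(\log\Delta)/8\rfloor,\qquad L=2\lfloor\Delta/20\rfloor,\qquad
D=2\bigl\lfloor\min\{R\sqrt k,\Delta/10\}/2\bigr\rfloor.
$$
Then $D\ge R^2$ and $2(D+2L+1)\le\Delta$. Since $18^R\le\Delta^{0.37}$, we also have
$L\ge10^9\cdot18^R\sqrt D$. Let $M=Ds$ be the least multiple of $D$ which is at least
$4k+10^{-6}\sqrt{Dk}$. We have $D^2\le R^2k\le R^2M$, that is, $D\le R^2s$. The ratio
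$k/D\ge\sqrt k/R\ge8\sqrt{c_2}$ is large, so $s$ is large and $D<10^{-6}\sqrt{Dk}$.
Thus
$$
M-4k<2\cdot10^{-6}\sqrt{Dk}\le10^{-6}\sqrt{DM}.
$$
By Lemma~\ref{brouwer}, $ch_k(G)>M/2\ge2k+10^{-6}\sqrt{Dk}/2$, which is a bound of the
required order.

\medskip\noindent{\bf Case 2:}\, $3\le\Delta<\Delta_0$.

\noindent
It suffices to find a bipartite graph of maximum degree at most $3$ whose $k$th
choice number exceeds $2k+d$, where $d=\lfloor c_7\sqrt k\rfloor$ for a small constant
$c_7$. Put $k'=k-\Delta_0d\ge k/2$. By Case 1, if $c_7$ is small enough there is a
bipartite graph $G$ of maximum degree at most $\Delta_0$ with
$$
ch_{k'}(G)>2k'+(2\Delta_0+1)d=2k+d.
$$
Replace every vertex $v$ of $G$ by a path $v_0v_1\cdots v_{2\Delta_0}$, and attach the
edges at $v$ to distinct vertices of even index. The resulting graph $G'$ is bipartite
and has maximum degree at most $3$.

Suppose that $G'$ is $(2k+d:k)$-choosable. Given lists of size $2k+d$ on $G$, put the
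list of $v$ on its whole path, and take a $k$-fold coloring of $G'$. The sets on $v_i$
and $v_{i+2}$ both lie among the $k+d$ colors not used on $v_{i+1}$, so the second omits
at most $d$ colors of the first. Hence at least $k'$ colors are common to all the
vertices of even index on the path. These common colors give a $k'$-fold coloring of
$G$, contrary to the choice of $G$. $\Box$

\medskip\noindent{\bf Proof of Theorem~\ref{main}}\,
Put $t=\min\{\eps^{-4}\log^2\Delta,\eps^{-2}\Delta\}$. If $k$ exceeds a large constant
multiple of $t$, then Theorem~\ref{polylog} or Theorem~\ref{sqrt} gives
$ch_k(G)\le(1+\eps)k\chi_f(G)$. For the other direction take $k=\lfloor c_8t\rfloor$,
where $c_8<1$ and $c_3c_8^{-1/4}>2$. Since $t\ge\eps^{-2}\log^2\Delta$, we have
$k\ge c_2\log^2\Delta$ when $\eps_0$ is small. The graph of Theorem~\ref{lower} has
$\chi_f(G)=2$ and $ch_k(G)\ge2k+c_3c_8^{-1/4}\eps k>2(1+\eps)k$. $\Box$

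\medskip\noindent{\bf Proof of Corollary~\ref{bip}}\,
The lower bound is Theorem~\ref{lower}. Since $k\ge c_2\log^2\Delta$,
Theorem~\ref{polylog} gives the upper bound $O(k^{3/4}\sqrt{\log\Delta})$. If
$\sqrt{\Delta k}$ is the smaller of the two terms, then
$k\ge\Delta^2/\log^2\Delta\ge\Delta$, and Theorem~\ref{sqrt} gives the upper bound
$O(\sqrt{\Delta k})$. $\Box$

\end{document}
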